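\documentclass[10pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\supp}{supp}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title[Groups that cannot act by area-preserving homeomorphisms]{On torsion-free groups that cannot act on surfaces by area-preserving homeomorphisms}
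\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an infinite, finitely presented, torsion-free group whose only action by area-preserving homeomorphisms on any compact surface is the trivial one. This settles the measure-preserving case of a problem recorded by Mann and Tshishiku. The main step is a rigidity theorem that assumes no differentiability: if a Kazhdan group acts on a closed surface by homeomorphisms isotopic to the identity, then every ergodic invariant measure is profinite. In particular, Kazhdan groups of area-preserving homeomorphisms of the sphere, the disk or the torus are residually finite.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a compact connected surface, possibly non-orientable or with boundary, and let $\mu$ be a Borel probability measure on $S$. Write $\Homeo(S,\mu)\le\Homeo(S)$ for the group of homeomorphisms preserving $\mu$. The basic example is normalized area. We are concerned with the question of which countable groups embed in $\Homeo(S,\mu)$. Torsion provides easy obstructions, since the finite groups acting on $S$ are classified. Mann--Tshishiku \cite[Problem 1.2]{MT} ask for a finitely generated \emph{torsion-free} group that does not embed in $\Homeo(S)$ for some $S$; see also Chen--Markovic \cite{CM}.

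For diffeomorphisms much is known. Polterovich \cite{Pol}, Franks--Handel \cite{FH} and Brown--Fisher--Hurtado \cite{BFH} rule out actions of higher-rank lattices. Zimmer \cite{Zim91} showed that a smooth volume-preserving action of a Kazhdan group (a countable group with property (T)) has discrete spectrum if it preserves a measurable Riemannian metric. Fisher--Silberman \cite{FS} used this to produce torsion-free groups with no smooth volume-preserving actions. Most recently, it is shown in \cite{GTZ} that every measure-preserving $C^9$ action of a Kazhdan group on a closed surface has finite image.

All of these arguments use the derivative. For homeomorphisms, Le Roux \cite{LeR} found torsion-free groups with no \emph{free} action on the plane. One might hope to obstruct faithful actions by orderability, as in dimension one, but Hyde \cite{Hyde} showed that the group of homeomorphisms of the disk fixing the boundary is not left-orderable. To our knowledge, no countable torsion-free group was known not to embed in the area-preserving homeomorphism group of even one surface.

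\begin{theorem}\label{theorem:main}
There is an infinite, finitely presented, torsion-free group $G$ with the following property. For every action of $G$ by homeomorphisms on a compact surface $S$, every invariant Borel probability measure is supported on the set of global fixed points. In particular, if $\mu$ has full support, then every homomorphism $G\to\Homeo(S,\mu)$ is trivial.
\end{theorem}

Theorem \ref{theorem:main} comes from a constraint on Kazhdan groups. Let $\widehat S$ be the closed orientable surface obtained from $S$ by coning off the boundary circles and then, if $S$ is non-orientable, passing to the orientation cover. An action of $\Gamma$ on $S$ induces an orientation-preserving action on $\widehat S$ of a subgroup $\Gamma^+$ of index at most $2$. Call the action \emph{almost isotopically trivial} if $\Gamma^+\to\Mod(\widehat S)$ has finite image. The \emph{finite residual} $R(\Gamma)$ is the intersection of all finite-index subgroups of $\Gamma$.

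\begin{theorem}\label{theorem:residual}
Let a Kazhdan group $\Gamma$ act on a compact surface $S$ by homeomorphisms. If $\widehat S$ has genus at least $3$, assume that the action is almost isotopically trivial. Then $R(\Gamma)$ fixes pointwise the support of every invariant Borel probability measure.
\end{theorem}

Thus a Kazhdan group of area-preserving homeomorphisms of the sphere, the disk or the torus is residually finite. Theorem \ref{theorem:residual} in turn follows from a description of the invariant measures. We write $\Homeo_0(S)$ for the group of homeomorphisms isotopic to the identity, and $\T^2=\R^2/\Z^2$.

\begin{theorem}\label{theorem:profinite}
Let $S$ be closed and orientable, let $\Gamma$ be a Kazhdan group, and let $\Gamma\to\Homeo_0(S)$ be an action with an ergodic invariant Borel probability measure $\mu$. Then there are a profinite group $K$, a homomorphism $\Gamma\to K$ with dense image, and a closed subgroup $K_0\le K$, such that $K$ acts faithfully on $K/K_0$ and
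\[
(S,\mu)\cong (K/K_0,\mathrm{Haar})
\]
as measured $\Gamma$-spaces. Moreover, every finite subgroup of $K$ embeds in $\SO(3)$ or in $\T^2$.
\end{theorem}

\begin{remark}
Theorem \ref{theorem:profinite} has no analogue in dimension $3$, where $\SL_3(\Z)$ acts on the torus with Lebesgue measure weakly mixing and the relevant braid groups are absent.
\end{remark}

\begin{remark}\label{remark:limits}
Two things are not proved here. The problem of Mann--Tshishiku is not settled for actions without an invariant measure of full support. We also do not show that $K$ is finite, so the topological Zimmer conjecture for area-preserving actions of residually finite lattices is reduced, but not resolved; see Corollary \ref{corollary:lattices}.
\end{remark}

The strategy has a parallel in Salter--Tshishiku \cite{ST}. They produce a finite invariant set and determine how it is permuted. They then play a group with no homomorphisms to $\Z$ against a locally indicable group, which the Thurston stability theorem \cite{Thu} supplies at a fixed point. Homeomorphisms satisfy no such stability theorem, and here the braid group changes sides. The locally indicable target is a pure braid group, the finite invariant set is replaced by an invariant \emph{random} configuration, and property (T) serves as a measurable form of non-indicability. The outcome is that every symmetry of an ergodic random configuration must lift to a braid of finite order, and there are too few of those. Braid-valued cocycles of random configurations go back to Gambaudo--Ghys \cite{GG}. The passage from discrete spectrum to non-existence of actions is the one used in \cite{FS}.

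Section \ref{section:braids} collects the facts we need about braids. Theorem \ref{theorem:profinite} is proved in Section \ref{section:proof}, and Theorems \ref{theorem:residual} and \ref{theorem:main} in Section \ref{section:examples}. Section \ref{section:extension} treats finite orbits, lattices and open surfaces.

\section{From configurations to braids}\label{section:braids}

In this section and the next, $S$ is closed, connected and oriented. Fix $n\ge3$ and a set $P=\{p_1,\dots,p_n\}\subset S$. Let $\Mod(S,P)$ be the mapping class group of $S$ with these marked points, and set
\[
\Lambda_n=\ker\big(\Mod(S,P)\to\Mod(S)\big).
\]
This is the image of the surface braid group $B_n(S)$ under the point-pushing map \cite[Section 9.1.4]{FM}. Let $P\Lambda_n\le\Lambda_n$ be the subgroup fixing each $p_i$, and let $\PConf_n(S)$ be the space of ordered $n$-tuples of distinct points of $S$.

\begin{definition}
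A \emph{marking} is an element $h\in\Homeo_0(S)$, considered up to precomposition by homeomorphisms isotopic to the identity rel $P$. The space of markings is denoted $\mathcal M_n$.
\end{definition}

The map $[h]\mapsto(h(p_1),\dots,h(p_n))$ is a covering map $\mathcal M_n\to\PConf_n(S)$. There are two commuting actions on $\mathcal M_n$.
\begin{enumerate}[(M1)]
\item $\Homeo_0(S)$ acts on the left by postcomposition, covering its action on $\PConf_n(S)$.
\item $\Lambda_n$ acts freely on the right by precomposition. Two markings lie in the same $\Lambda_n$-orbit exactly when they cover the same unordered configuration. They lie in the same $P\Lambda_n$-orbit exactly when they cover the same ordered one.
\end{enumerate}

A group is \emph{poly-free} if it has a finite subnormal series whose quotients are countable free groups. Such groups are locally indicable.

\begin{proposition}\label{proposition:braids}\mbox{ }
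\begin{enumerate}[(i)]
\item The group $P\Lambda_n$ is poly-free.
\item Every finite subgroup of $\Lambda_n$ embeds in $\SO(3)$ or in $\T^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), define $P\Lambda_k$ in the same way for all $k\ge0$. Whenever $S\setminus\{p_1,\dots,p_k\}$ has negative Euler characteristic, the Birman exact sequence \cite[Theorem 4.6]{FM} restricts to
\[
1\to\pi_1\big(S\setminus\{p_1,\dots,p_k\}\big)\to P\Lambda_{k+1}\to P\Lambda_k\to1.
\]
The kernel is free if $k\ge1$. If $k=0$ it is a closed surface group, which is an extension of $\Z$ by a free group. The claim follows by induction, starting from $P\Lambda_3=1$ for the sphere, $P\Lambda_1=1$ for the torus, and $P\Lambda_0=1$ in higher genus.

For (ii), note that $\chi(S\setminus P)<0$. By Kerckhoff's solution of the Nielsen realization problem \cite[Theorem 7.2]{FM}, a finite subgroup $A\le\Lambda_n$ is isomorphic to a group of automorphisms of some complex structure on $S$, representing the given mapping classes. These automorphisms are isotopic to the identity of $S$. In genus at least $2$ they are therefore trivial, and on the torus they are translations. On the sphere they form a finite group of M\"obius transformations, which is conjugate into $\SO(3)$.
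\end{proof}

\section{Proof of Theorem \ref{theorem:profinite}}\label{section:proof}

A \emph{$\Gamma$-space} will mean a standard probability space with a measure-preserving action of $\Gamma$. Identities between measurable maps are understood to hold almost everywhere. Our method is to lift equivariant maps $Y\to\PConf_n(S)$, defined on $\Gamma$-spaces $Y$, to equivariant maps $Y\to\mathcal M_n$, and then to compare the lift with the symmetries of $Y$.

\para{Step 1: Kazhdan groups and poly-free targets}
A \emph{cocycle} with values in a countable group $F$ is a measurable map $c:\Gamma\times Y\to F$ satisfying $c(\gamma\gamma',y)=c(\gamma,\gamma'y)\,c(\gamma',y)$. It is a \emph{coboundary} if $c(\gamma,y)=\varphi(\gamma y)\varphi(y)^{-1}$ for some measurable $\varphi:Y\to F$. The next result takes the place of Thurston stability. For free groups it is due to Adams--Spatzier \cite{AS}; we include a proof.

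\begin{theorem}\label{theorem:cocycle}
Let $\Gamma$ be a Kazhdan group and $(Y,m)$ an ergodic $\Gamma$-space. Every cocycle with values in a poly-free group $F$ is a coboundary.
\end{theorem}

\begin{proof}
Suppose first that $F$ is free. Embed $F$ in the free group of rank $2$, and let $|\cdot|$ be the word length there. For $t>0$ the function $w\mapsto e^{-t|w|}$ is positive definite \cite[Lemma 1.2]{Haa}. So there is a unitary representation $(\pi_t,H_t)$ of $F$ with a cyclic unit vector $v_t$ satisfying $\langle\pi_t(w)v_t,v_t\rangle=e^{-t|w|}$. For each $u\in H_t$, the function $w\mapsto\langle u,\pi_t(w)v_t\rangle$ vanishes at infinity on $F$. Indeed, this holds when $u$ is a translate of $v_t$, and these translates span a dense subspace.

Let $\Gamma$ act unitarily on $L^2(Y;H_t)$ by $(\gamma\xi)(\gamma y)=\pi_t(c(\gamma,y))\,\xi(y)$. For each $\gamma$, the constant function $v_t$ satisfies
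\[
\langle\gamma v_t,v_t\rangle=\int_Y e^{-t|c(\gamma,y)|}\,dm(y)\longrightarrow1\qquad\text{as }t\to0.
\]
By property (T), for small $t$ there is a nonzero invariant vector $\xi$, so that $\xi(\gamma y)=\pi_t(c(\gamma,y))\,\xi(y)$. By ergodicity, $\xi(y)\ne0$ almost everywhere.

The function $w\mapsto|\langle\xi(y),\pi_t(w)v_t\rangle|$ is nonzero and vanishes at infinity. It therefore attains its maximum on a finite nonempty set $E_y\subset F$, and
\[
E_{\gamma y}=c(\gamma,y)E_y.
\]
There are only countably many finite subsets of $F$, so by ergodicity almost every $E_y$ is a left translate $\varphi(y)E$ of a single set $E$. Since $F$ is torsion-free, no nontrivial element stabilizes $E$. Hence $\varphi(y)$ is uniquely determined, and $\varphi(\gamma y)=c(\gamma,y)\varphi(y)$.

In general, let $F_1\trianglelefteq F$ be the next term of the subnormal series. By the free case, the image of $c$ in $F/F_1$ is the coboundary of some map, which we lift to $\psi:Y\to F$. The cocycle $\psi(\gamma y)^{-1}c(\gamma,y)\psi(y)$ takes values in $F_1$, and we conclude by induction on the length of the series.
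\end{proof}

\begin{remark}\label{remark:point}
When $Y$ is a point, Theorem \ref{theorem:cocycle} says that every homomorphism from a Kazhdan group to a poly-free group is trivial.
\end{remark}

\para{Step 2: Symmetries of a random configuration lift to braids}
From now on $\Gamma$ is a Kazhdan group acting on $S$ through $\Homeo_0(S)$.

\begin{proposition}\label{proposition:lift}
Let $Y$ be an ergodic $\Gamma$-space, let $n\ge3$, and let
\[
x=(x_1,\dots,x_n):Y\to\PConf_n(S)
\]
be measurable and $\Gamma$-equivariant. Suppose that a subgroup $A$ of the symmetric group $S_n$ acts on the right of $Y$, preserving the measure and commuting with $\Gamma$, and that $x_i(ya)=x_{a(i)}(y)$ for all $a\in A$ and all $i$. Then $A$ embeds in $\Lambda_n$, and hence in $\SO(3)$ or in $\T^2$.
\end{proposition}

\begin{proof}
Choose a measurable lift $s_0:Y\to\mathcal M_n$ of $x$. The markings $\gamma s_0(y)$ and $s_0(\gamma y)$ cover the same ordered configuration. By (M2),
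\[
\gamma s_0(y)=s_0(\gamma y)\,c(\gamma,y)
\]
for a unique $c(\gamma,y)\in P\Lambda_n$. Because the left and right actions commute, $c$ is a cocycle. By Proposition \ref{proposition:braids}(i) and Theorem \ref{theorem:cocycle}, we can write $c(\gamma,y)=\varphi(\gamma y)\varphi(y)^{-1}$. Then $s(y)=s_0(y)\varphi(y)$ is a lift of $x$ satisfying
\[
s(\gamma y)=\gamma s(y).
\]

For $a\in A$, the markings $s(ya)$ and $s(y)$ cover the same unordered configuration. So $s(ya)=s(y)\lambda_a(y)$ for a unique $\lambda_a(y)\in\Lambda_n$. Applying $\gamma$ to both sides shows that $\lambda_a(\gamma y)=\lambda_a(y)$. By ergodicity, $\lambda_a$ is constant. The computation
\[
s(y)\lambda_{ab}=s(yab)=s(ya)\lambda_b=s(y)\lambda_a\lambda_b
\]
shows that $a\mapsto\lambda_a$ is a homomorphism.

Finally, if $s(y)=[h]$, then $h\lambda_a(p_i)=x_i(ya)=x_{a(i)}(y)=h(p_{a(i)})$. Thus $\lambda_a$ induces the permutation $a$ on $P$, and the homomorphism is injective. The last assertion is Proposition \ref{proposition:braids}(ii).
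\end{proof}

\para{Step 3: Discrete spectrum}
We quote three results from ergodic theory. Recall that a $\Gamma$-space has \emph{discrete spectrum} if its $L^2$-space is a direct sum of finite-dimensional representations. The notion of a distal space enters only as the link between (a) and (b).

\begin{theorem}\label{theorem:structure}
Let $X$ be an ergodic $\Gamma$-space, with $\Gamma$ countable.
\begin{enumerate}[(a)]
\item \emph{(Furstenberg, Zimmer; see \cite[Chapters 9--10]{Gla})} There is a distal factor $Z$ of $X$ such that the extension $X\to Z$ is weakly mixing. In particular, all of the relatively independent products $X\times_Z\cdots\times_ZX$ are ergodic.
\item \emph{(Chifan--Peterson; see \cite{IT})} If $\Gamma$ has property (T) and $X$ is distal, then $X$ has discrete spectrum.
\item \emph{(Mackey \cite{Mac})} If $X$ has discrete spectrum, then $X\cong K/K_0$ for a compact metrizable group $K$, a closed subgroup $K_0$, and a homomorphism $\Gamma\to K$ with dense image.
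\end{enumerate}
\end{theorem}

\begin{lemma}\label{lemma:discrete}
If $\mu$ is an ergodic invariant measure on $S$, then $X=(S,\mu)$ has discrete spectrum.
\end{lemma}

\begin{proof}
Let $X\to(Z,\nu)$ be as in Theorem \ref{theorem:structure}(a), and disintegrate $\mu=\int\mu_z\,d\nu(z)$. The diagonal of $X\times_ZX$ is invariant, so it has measure $0$ or $1$.

Suppose that it has measure $0$. Then the ergodic measure $\int\mu_z^{\otimes6}\,d\nu(z)$ on $S^6$ is carried by $\PConf_6(S)$, and it is invariant under all permutations of the coordinates. By Proposition \ref{proposition:lift}, the symmetric group $S_6$ embeds in $\SO(3)$ or $\T^2$. This is false, since the finite subgroups of $\SO(3)$ are cyclic, dihedral, $A_4$, $S_4$ or $A_5$.

So the diagonal has measure $1$. Then almost every $\mu_z$ is a point mass, and $X=Z$ is distal. Now apply Theorem \ref{theorem:structure}(b).
\end{proof}

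By Theorem \ref{theorem:structure}(c), there is an isomorphism of $\Gamma$-spaces $\theta:K/K_0\to(S,\mu)$. After dividing $K$ by the kernel of its action on $K/K_0$, we may assume that this action is faithful.

\para{Step 4: The compact group is profinite}

\begin{lemma}\label{lemma:finite}
Every finite subgroup $A\le K$ embeds in $\SO(3)$ or in $\T^2$.
\end{lemma}

\begin{proof}
If $K/K_0$ has at most two points, then $|K|\le2$ and there is nothing to prove. Otherwise, take a finite union $\{\sigma_1,\dots,\sigma_n\}\subset K/K_0$ of $A$-orbits, with $n\ge3$, on which $A$ acts faithfully. Regard $A$ as a subgroup of $S_n$ by $a\sigma_i=\sigma_{a(i)}$.

Let $Y=K$ with Haar measure. The left action of $\Gamma$ on $Y$ is ergodic because $\Gamma$ has dense image, and it commutes with right multiplication by $A$. Define $x_i(k)=\theta(k\sigma_i)$. Each $k\sigma_i$ is distributed according to the Haar measure of $K/K_0$, and $\theta$ is injective on a conull set. So the $x_i$ are defined and pairwise distinct almost everywhere. They are $\Gamma$-equivariant, and $x_i(ka)=x_{a(i)}(k)$. Hence Proposition \ref{proposition:lift} applies.
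\end{proof}

To finish the proof of Theorem \ref{theorem:profinite}, we must show that the identity component $K^\circ$ is trivial. We use the following observation. If $q:K\to L$ is a continuous surjection onto a Lie group, then $q(K^\circ)=L^\circ$, and a finite-index subgroup of $\Gamma$, itself a Kazhdan group, maps densely into $L^\circ$.

Suppose that $K^\circ$ is nontrivial and abelian. By the Peter--Weyl theorem we can choose $q$ so that $L^\circ$ is a nontrivial torus. This contradicts the fact that Kazhdan groups have finite abelianization.

Suppose that $K^\circ$ is nonabelian. Then it has a closed normal subgroup $H$ that is a connected almost simple compact Lie group \cite[Theorem 9.24]{HM}. Choose $q$ nontrivial on $H$, so that $L^\circ$ surjects onto the adjoint group of $H$. Kazhdan subgroups of $\SO(3)$ are finite \cite{Zim84}, so $H$ has rank $r\ge2$.

Let $T$ be a maximal torus of $H$, and let $T[5]\cong(\Z/5)^r$ be its $5$-torsion subgroup. Inside the rank-one subgroup attached to a root, choose an element $w$ of finite order representing the root reflection. It normalizes $T$ and inverts a circle in $T$, so it acts nontrivially on $T[5]$. The finite group generated by $T[5]$ and $w$ is therefore nonabelian and contains $(\Z/5)^2$. It embeds in neither $\T^2$ nor $\SO(3)$, contrary to Lemma \ref{lemma:finite}. Hence $K^\circ=1$, and $K$ is profinite. \qed

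\section{Torsion-free groups that do not act}\label{section:examples}

Now let $S$ be any compact connected surface. Homeomorphisms of $S$ extend over the cones on the boundary circles. In the non-orientable case, each extension has a unique orientation-preserving lift to $\widehat S$. Both operations respect composition. An invariant measure $\mu$ on $S$ gives an invariant measure $\widehat\mu$ on $\widehat S$, split equally between the two sheets in the non-orientable case. An element that fixes $\supp\widehat\mu$ pointwise also fixes $\supp\mu$ pointwise.

\begin{lemma}\label{lemma:lowgenus}
If $\widehat S$ has genus at most $2$, then every action of a Kazhdan group on $S$ is almost isotopically trivial.
\end{lemma}

\begin{proof}
In genus $0$ the group $\Mod(\widehat S)$ is trivial, and in genus $1$ it is the virtually free group $\SL_2(\Z)$. In genus $2$, its quotient by the hyperelliptic involution is the mapping class group of the sphere with six marked points \cite[Section 9.4]{FM}. That group is virtually poly-free by Proposition \ref{proposition:braids}(i). Since property (T) passes to finite-index subgroups, Remark \ref{remark:point} applies in each case.
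\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:residual}]
By hypothesis or by Lemma \ref{lemma:lowgenus}, a finite-index subgroup $\Gamma_0\le\Gamma$ acts on $\widehat S$ through $\Homeo_0(\widehat S)$. It is a Kazhdan group, and $R(\Gamma_0)=R(\Gamma)$.

Let $\gamma\in R(\Gamma_0)$. Then $\gamma$ has trivial image in every profinite group. By Theorem \ref{theorem:profinite}, the set $\Fix(\gamma)\subset\widehat S$ has full measure for every $\Gamma_0$-ergodic measure. By the ergodic decomposition, it has full $\widehat\mu$-measure. Being closed, it contains $\supp\widehat\mu$.
\end{proof}

\begin{remark}\label{remark:monster}
A finitely generated example as in Theorem \ref{theorem:main} is now immediate. Let $\Gamma$ be a Kazhdan group with no proper finite-index subgroup. Mapping class groups are residually finite \cite{Gro}, so every action of $\Gamma$ is almost isotopically trivial, and $R(\Gamma)=\Gamma$. Infinite torsion-free groups of this kind exist. By Ol'shanskii \cite[Corollary 1]{Ols}, a torsion-free cocompact lattice in $\Sp(2,1)$ has a nonabelian torsion-free quotient all of whose proper subgroups are cyclic. Such a quotient has no proper finite-index subgroup, because a torsion-free virtually cyclic group is cyclic.
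\end{remark}

For a finitely presented example we start from an explicit lattice. Let $\Delta$ be the preimage, in the universal cover of $\Sp_4(\R)$, of the level $3$ congruence subgroup $\Sp_4(\Z)[3]$. There is a central extension
\[
1\to\langle z\rangle\cong\Z\to\Delta\to\Sp_4(\Z)[3]\to1,
\]
so $\Delta$ is finitely presented and torsion-free. It is a Kazhdan group, being a lattice in a Lie group with property (T) \cite[Section 1.7]{BHV}. By a theorem of Deligne \cite{Del}, every finite-index subgroup of $\Delta$ contains $z^2$.

\begin{proposition}\label{proposition:deligne}
For every action of $\Delta$ by homeomorphisms on a compact surface $S$, the element $z^2$ fixes pointwise the support of every invariant Borel probability measure. In particular, $\Delta$ does not embed in $\Homeo(S,\mu)$ for any $\mu$ of full support.
\end{proposition}

\begin{proof}
Since $z^2\in R(\Delta)$, Theorem \ref{theorem:residual} reduces us to showing that $\rho:\Delta^+\to\Mod(\widehat S)$ has finite image. The target is residually finite, so $\rho(z^2)=1$.

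Let $\Delta_0$ be the preimage under $\rho$ of a torsion-free finite-index subgroup of $\Mod(\widehat S)$. The group $\rho(\Delta_0\cap\langle z\rangle)$ is finite and torsion-free, hence trivial. So $\rho|_{\Delta_0}$ factors through a finite-index subgroup of $\Sp_4(\Z)$. By Farb--Masur \cite{FMa}, every homomorphism from an irreducible higher-rank lattice to a mapping class group has finite image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
We use the Adian--Rabin construction in the form given by Miller \cite[Lemma 3.6]{Mil}. From a finitely presented group $\Delta$ and an element $w\ne1$, it produces a finitely presented group $G$ that contains $\Delta$ and is normally generated by $w$. The group $G$ is an amalgamated product of $\Delta*F_2$ and $F_2$, where $F_2$ is free of rank $2$. So $G$ is torsion-free whenever $\Delta$ is. Apply this to the lattice above, with $w=z^2$.

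Let $G$ act on $S$ preserving $\mu$. The set $\supp\mu$ is $G$-invariant, so its pointwise stabilizer is a normal subgroup of $G$. This subgroup contains $z^2$ by Proposition \ref{proposition:deligne}, and is therefore all of $G$.
\end{proof}

\section{Extensions}\label{section:extension}

\subsection{Finite orbits}
Zimmer \cite{Zim84} deduced from Thurston stability that a $C^1$ action of a Kazhdan group on a compact surface is finite as soon as it has one finite orbit. The following is a counterpart for homeomorphisms.

\begin{theorem}\label{theorem:orbits}
Let a Kazhdan group $\Gamma$ act on a compact surface $S$ by homeomorphisms, and suppose that the action is almost isotopically trivial. Then a single finite-index subgroup of $\Gamma$ fixes every point that has a finite orbit. In particular, if such points are dense, then the action factors through a finite group.
\end{theorem}

\begin{proof}
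As in Section \ref{section:examples}, we may assume that $S=\widehat S$ and that $\Gamma$ acts through $\Homeo_0(S)$. Apply Theorem \ref{theorem:profinite} to the uniform measure on a finite orbit. The permutation group $K$ induced on that orbit embeds in $\SO(3)$ or $\T^2$, so it has an abelian subgroup of index at most $12$.

Let $\Gamma_1$ be the intersection of all subgroups of $\Gamma$ of index at most $12$. It has finite index because $\Gamma$ is finitely generated, and its image in $K$ is abelian. Hence $[\Gamma_1,\Gamma_1]$ fixes the orbit pointwise. This subgroup does not depend on the orbit, and it has finite index by property (T).
\end{proof}

\subsection{Lattices}
Lattices in higher-rank simple Lie groups are Kazhdan groups, and their actions are almost isotopically trivial by \cite{FMa}. Theorems \ref{theorem:profinite} and \ref{theorem:orbits} therefore give the following.

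\begin{corollary}\label{corollary:lattices}
Let $\Gamma$ be a lattice in a connected simple Lie group with finite center and real rank at least $2$. Let $\Gamma$ act by homeomorphisms on a closed orientable surface, preserving a probability measure $\mu$ of full support. Then the ergodic components of $\mu$ under some finite-index subgroup are all profinite. If almost all of them are finite, then the action factors through a finite group.
\end{corollary}

What remains of the topological Zimmer conjecture for these actions is to exclude infinite profinite components. Our method does not do this when $K$ is torsion-free, since Lemma \ref{lemma:finite} then gives no information.

\subsection{Open surfaces}
Let $S$ be a connected surface of finite genus without boundary. By the classification of noncompact surfaces \cite{Ric}, its end compactification is a closed surface, and every homeomorphism of $S$ extends to it. Theorem \ref{theorem:main} therefore holds for $S$ as well. In particular, $G$ has no nontrivial action on the plane that preserves a probability measure of full support.

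\end{document}
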